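\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Hy}{\mathbb H^3}
\newcommand{\HFa}{\widehat{\mathrm{HF}}}
\newcommand{\HFp}{\mathrm{HF}^+}
\newcommand{\HM}{\mathrm{HM}}
\newcommand{\Spinc}{\mathrm{Spin}^c}
\newcommand{\s}{\mathfrak s}
\newcommand{\EE}{\mathcal E}
\newcommand{\NN}{\mathcal N}
\newcommand{\alphas}{\boldsymbol\alpha}
\newcommand{\betas}{\boldsymbol\beta}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\hull}{hull}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title{Heegaard Floer homology and hyperbolic volume in towers of covers}
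\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X_n$ be any cofinal sequence of finite regular covers of a closed hyperbolic $3$--manifold. We prove that $\log\dim\HFa(X_n)$ is asymptotically at least $\vol(X_n)/6\pi$, and at most a universal multiple of $\vol(X_n)$. The lower bound is the rate that $L^2$--torsion predicts for the torsion of the first homology. The main tool is a theorem which turns any taut sutured structure on a convex cocompact subgroup into a piece of a taut decomposition of a finite cover.
\end{abstract}

\maketitle

\section{Introduction}

Heegaard Floer homology \cite{OS1,OS2} assigns to a closed oriented $3$--manifold $Y$ a finite dimensional vector space $\HFa(Y)$ over $\Z/2\Z$, together with several refinements. Sarkar and Wang showed how to read this vector space off a nice Heegaard diagram \cite{SW}. Ozsv\'ath, Stipsicz and Szab\'o then gave a purely topological construction based on pair-of-pants decompositions \cite{OSS}. One of their goals was to connect the invariant with classical features of $3$--manifolds.

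Such connections are well established for the Thurston norm and for fibrations. Much less is known about hyperbolic geometry. Lin and Lipnowski deduced the vanishing of reduced Floer homology from spectral data \cite{LL}. Liu compared entropy with volume by bounding the size of Floer complexes from above \cite{LiuEnt}. For covering spaces, Lidman and Manolescu proved that Floer homology cannot drop in a regular cover of prime power degree between rational homology spheres \cite{LM}. None of these results bounds Floer homology from below by volume.

Here we prove such a bound for deep covers. Throughout, hyperbolic $3$--manifolds are closed, connected and oriented.

\begin{defn}
A sequence $X_n\to Y$ of connected finite regular covers is \emph{cofinal} if every connected finite cover of $Y$ is covered by $X_n$ for all sufficiently large $n$.
\end{defn}

\begin{thm}\label{thm:main}
There is a universal constant $C$ such that, for every hyperbolic $3$--manifold $Y$ and every cofinal sequence $X_n$ of regular covers of $Y$,
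\[
\frac1{6\pi}\ \le\ \liminf_{n\to\infty}\frac{\log\dim\HFa(X_n)}{\vol(X_n)}\ \le\ \limsup_{n\to\infty}\frac{\log\dim\HFa(X_n)}{\vol(X_n)}\ \le\ C .
\]
The lower bound holds already for the part of $\HFa(X_n)$ in non-torsion $\Spinc$ structures.
\end{thm}

Thus the Floer homology groups along any one cofinal sequence determine $\vol(Y)$ up to a universal factor.

The number $1/6\pi$ comes from the $L^2$--torsion of $\Hy$ \cite{LS}. Bergeron--Venkatesh, L\^e and L\"uck conjectured, in various forms, that it is the growth rate of the torsion subgroup of $H_1$ in towers of covers \cite{BV,Le,Luck}. L\^e proved the corresponding upper bound \cite{Le}, and Liu constructed irregular towers with some exponential torsion growth \cite{LiuOdd}. In the other direction, Guo found towers over a cusped manifold that have no torsion at all \cite{Guo}, and Kammeyer disproved the general conjecture on approximating Fuglede--Kadison determinants \cite{Kam}. Theorem~\ref{thm:main} says that Floer homology reaches the predicted rate along \emph{every} cofinal regular sequence, whatever the torsion of $H_1$ does.

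The topological input is a second theorem. To state it, we need a way to close up a sutured manifold.

\begin{defn}
Suppose that $(H,\gamma)$ is a balanced sutured manifold. A \emph{product extension} of $H$ is a manifold $H'=H\cup(E\times[-1,1])$. Here $E$ is a compact oriented surface, each of whose components has positive genus and nonempty boundary, and $\partial E\times[-1,1]$ is identified with $\gamma$. The boundary of $H'$ consists of the closed surfaces $F_\pm=R_\pm(\gamma)\cup(E\times\{\pm1\})$. We co-orient $F_+$ out of $H'$ and $F_-$ into $H'$.
\end{defn}

\begin{thm}\label{thm:real}
Let $Y=\Hy/\Gamma$ be a hyperbolic $3$--manifold, and let $K\subset\Gamma$ be a nontrivial convex cocompact subgroup of infinite index. Suppose that its Kleinian manifold $H$ is given any taut balanced sutured structure. Then there are
\begin{itemize}
\item a finite index normal subgroup $\Gamma_0\subset\Gamma$,
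\item a product extension $H'$ of the cover $H_1\to H$ corresponding to $K\cap\Gamma_0$, and
\item an embedding of $H'$ in a finite cover $W$ of $Y$, inducing the given inclusion of $K\cap\Gamma_0$ in $\Gamma$,
\end{itemize}
such that $\pi_1(W)$ retracts onto $\pi_1(H')$, and $F_+$ and $F_-$ are norm-minimizing in $W$.
\end{thm}

The proof of the lower bound has three parts.
\begin{enumerate}
\item We find a quasi-Fuchsian surface $S$ in a cover of $Y$ which is nearly a fiber. Almost all of the $L^2$--torsion then comes from a \emph{transfer operator} $T$, which plays the role of the monodromy action on the homology of $S$.
\item In deep covers the singular values of $T^k$ are close to their $L^2$ counterparts. The eigenvalues need not be, and this is the difficulty in the conjectures on torsion growth. We avoid it by stacking $k$ copies of the complement of $S$ and joining the two ends of the stack by a system of sutured $1$--handles, which we call a \emph{crossbar}. In every cover, each lifted handle carries its own variable. An inequality of Gurvits then shows that the sutured torsion sees the singular values.
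\item Theorem~\ref{thm:real} places the crossbar in a finite cover of $Y$, at a cost in volume which does not depend on $k$. The excision theorems of Kronheimer and Mrowka show that the sutured torsion is a lower bound for Floer homology, in this cover and in all further covers.
\end{enumerate}
The first step grows out of Liu's semicontinuity theorem for the leading coefficient of the $L^2$--Alexander torsion \cite{LiuDeg}. Assembling covers by cutting and regluing along a quasi-Fuchsian surface also appears in \cite{LiuOdd}.

We do not prove that the limit in Theorem~\ref{thm:main} exists, and we do not determine its value. The theorem says nothing about the torsion of $H_1(X_n)$. It also does not cover towers, such as congruence towers, whose fundamental groups have trivial intersection but which are not cofinal in our sense.

Section~\ref{sec:real} contains the proof of Theorem~\ref{thm:real}. In Section~\ref{sec:floer} we bound Floer homology from below by sutured torsion. Section~\ref{sec:transfer} treats nearly fibered surfaces and their transfer operators, and Section~\ref{sec:cross} introduces the crossbar. These ingredients are assembled in Section~\ref{sec:proof}. The upper bound is an elementary count of generators in a multi-pointed Heegaard diagram, and it is given in an Appendix.

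\section{Sutured manifolds in finite covers}\label{sec:real}

Suppose that $Y=\Hy/\Gamma$ is a hyperbolic $3$--manifold. For $K\subset\Gamma$ we write $\Lambda(K)$ for the limit set, $\Omega(K)$ for the domain of discontinuity, and $\hull(K)$ for the convex hull of $\Lambda(K)$. The \emph{Kleinian manifold} of $K$ is $(\Hy\cup\Omega(K))/K$. In this paper ``convex cocompact'' includes the condition $\Omega(K)\ne\emptyset$.

The Thurston norm is denoted by $x$. We use the following results of Gabai \cite{Gabai}. The norm is multiplicative under finite covers, and it can be computed with singular surfaces. Tautness of a sutured manifold is preserved by finite covers and by attaching a product along the sutures. If a sutured manifold is taut, then $R_\pm$ remain norm-minimizing in its double along $R_+\cup R_-$.

\subsection{Kleinian groups}

We need four known results.

\begin{enumerate}
\item[(K1)] A finitely generated subgroup of $\Gamma$ with nonempty domain of discontinuity is convex cocompact. A closed orientable surface subgroup is either quasi-Fuchsian or a virtual fiber group. These are consequences of tameness and the covering theorem; see \cite{AFW}.

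\item[(K2)] A convex cocompact subgroup $K\subset\Gamma$ is a retract of a finite index subgroup \cite{Agol,HW}. A product of finitely many convex cocompact subgroups is closed in the profinite topology \cite{Min}. In particular, the Kleinian manifold of $K$ embeds in a finite cover of $Y$ whose fundamental group retracts onto $K$.

\item[(K3)] Any two disjoint closed round disks in $S^2=\partial\Hy$ are separated by the limit circle of a closed quasi-Fuchsian surface subgroup of $\Gamma$ \cite{KMar,BW}.

\item[(K4)] Let $K_1,K_2$ be convex cocompact groups with a common convex cocompact subgroup $J$. Suppose that a Jordan curve divides $S^2$ into $J$--invariant open disks $U_1,U_2$. Suppose also that $\overline U_i-\Lambda(J)$ lies in $\Omega(K_i)$, and that its quotient by $J$ embeds in $\Omega(K_i)/K_i$. Then $\langle K_1,K_2\rangle=K_1*_JK_2$. Its Kleinian manifold is obtained by gluing those of $K_1$ and $K_2$ along these two subsurfaces \cite[Chapter VII]{Maskit}.
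\end{enumerate}

\begin{lem}\label{lem:handles}
Suppose that a connected oriented manifold $H$ is obtained by attaching $1$--handles to a disjoint union of Kleinian manifolds of convex cocompact subgroups $K_j\subset\Gamma$. Then $H$ is the Kleinian manifold of a convex cocompact subgroup of $\Gamma$. The $j$th piece corresponds to a conjugate of $K_j$.
\end{lem}

\begin{proof}
Attach the handles one at a time. Choose small disjoint round disks $D,D'$ in the relevant domains of discontinuity, lying over the two attaching regions. Pairs of fixed points of elements of $\Gamma$ are dense in $S^2\times S^2$. So a high power $g$ of a suitable element maps the exterior of $D'$ into $D$.

If the handle joins two components, conjugate the second group by $g$ and take the group generated by the two. If it joins a component to itself, adjoin $g$. In both cases Klein's combination theorem \cite[Chapter VII]{Maskit} gives the required Kleinian manifold.
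\end{proof}

\subsection{Extending a subsurface}

Let $K\subset\Gamma$ be convex cocompact. Let $R$ be a compact connected incompressible subsurface of the boundary of its Kleinian manifold. Assume that $R$ has nonempty boundary and is not a disk. Let $U\subset\Omega(K)$ be a lift of the interior of $R$, and let $J\cong\pi_1(R)$ be its stabilizer.

The Kleinian manifold of $J$ is a handlebody, and $R$ lies in its boundary and carries its fundamental group. This handlebody is therefore $R\times[0,1]$. It follows that $\overline U$ is a closed disk whose boundary contains $\Lambda(J)$. Put $V=S^2-\overline U$. Then $V^*=\overline V-\Lambda(J)$ is connected, and $V^*/J$ is a copy of $R$.

\begin{lem}\label{lem:extend}
There is a closed quasi-Fuchsian surface subgroup $A\subset\Gamma$ such that $A\cap J$ has finite index in $J$, and $V^*$ lies in one component of $\Omega(A)$.
\end{lem}

\begin{proof}
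We first choose two finite families of surface subgroups.

Fix a small round circle $c$ in $U$. For each of finitely many generators $j$ of $J$, join $c$ to $jc$ by a chain of small round circles in $U$, in which consecutive circles cross. By (K3), approximate $c$ and the circles of these chains by limit circles of surface groups $B_1,\dots,B_p$. We take the approximations so close that consecutive circles still cross, and each limit circle lies in a closed round disk contained in $U$. Convex hulls of crossing circles intersect. Hence
\[
Z=J\cdot\bigcup_i\hull(B_i)
\]
is connected. So is $\Lambda_0=J\cdot\bigcup_i\Lambda(B_i)$, whose closure contains $\Lambda(J)$.

Since $V^*/J$ is compact, there are small closed round disks $D_1,\dots,D_q$ whose $J$--translates cover $V^*$. We may assume that slightly larger round disks still miss all $J$--translates of the disks in the previous paragraph. By (K3), choose a surface group $B'_l$ whose limit circle runs between $D_l$ and the boundary of the larger disk. Then
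\[
Z'=J\cdot\bigcup_l\hull(B_l')
\]
is disjoint from $Z$.

For each $i$ and $l$, the set of $g\in\Gamma$ for which $g\hull(B_l')$ meets $\hull(B_i)$ is a finite union of double cosets $B_igB_l'$. None of these meets $J$. By (K2) the sets $JB_igB_l'$ are closed in the profinite topology, and they do not contain $1$. So there is a finite index normal subgroup $\Gamma_1$ such that $\Gamma_1J$ misses all these double cosets. It follows that $Z$ and $Z'$ project to disjoint compact subsets of $\Hy/\Gamma_1$.

Choose a compact connected submanifold of $\Hy/\Gamma_1$ which contains the image of $Z$ and misses the image of $Z'$. Let $\widetilde N$ be the component of its preimage that contains $Z$. Let $K_0\subset\Gamma_1$ be the stabilizer of $\widetilde N$. This group is finitely generated. It contains $J\cap\Gamma_1$ and all the groups $jB_ij^{-1}\cap\Gamma_1$ with $j\in J$, so $\Lambda(K_0)\supset\overline{\Lambda_0}$.

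The connected set $\widetilde N$ misses $j\hull(B'_l)$, and it lies on the side away from $jD_l$. Thus $\Lambda(K_0)$ misses every $jD_l$, and hence misses $V^*$. By (K1), $K_0$ is convex cocompact.

Let $\Lambda_1$ be the component of $\Lambda(K_0)$ containing $\overline{\Lambda_0}$. Its stabilizer $K_1\subset K_0$ is convex cocompact with limit set $\Lambda_1$. Indeed, it is a conjugate of the group of one of the pieces obtained by cutting the Kleinian manifold of $K_0$ along a maximal system of compressing disks \cite{AM}.

Let $\Omega_0$ be the component of $\Omega(K_1)$ containing $V^*$, and let $A\subset K_1$ be its stabilizer. Since $\Lambda_1$ is connected, $\Omega_0$ is a disk. The quotient $\Omega_0/A$ is a closed surface, so $A$ is a closed surface group, and it is quasi-Fuchsian by (K1). Finally, $J\cap\Gamma_1$ preserves $\Lambda_1$ and $V^*$, so it lies in $A$.
\end{proof}

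\begin{proof}[Proof of Theorem~\ref{thm:real}]
Since $H$ is taut and is not a ball, the components of $R_+$ are incompressible and are not disks. Apply Lemma~\ref{lem:extend} to each of them. By (K2), we can choose a finite index normal subgroup $\Gamma_0$ so that $J\cap\Gamma_0\subset A$ for each of the resulting pairs $(J,A)$. Let $H_1$ be the Kleinian manifold of $K\cap\Gamma_0$.

Consider a component of $R_+(H_1)$. After conjugating by an element of $K$, its interior is $U/J_1$, where $J_1=J\cap\Gamma_0$. Let $\Omega_0\supset V^*$ be the component of $\Omega(A)$ given by the lemma. By Scott's theorem \cite{Scott}, there is a finite index subgroup $A'\subset A$ containing $J_1$ such that $V^*/J_1$ embeds in $F=\Omega_0/A'$.

We can also arrange that every component of its complement in $F$ has positive genus. To do so, first enlarge $J_1$ inside $A$ by Klein combination, attaching two crossing bands at each boundary curve. Then apply Scott's theorem to the enlarged surface.

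By (K4), the group generated by $K\cap\Gamma_0$ and $A'$ has as its Kleinian manifold the union of $H_1$ and $F\times[0,1]$, glued along the chosen component of $R_+(H_1)$. The other components of $R_+(H_1)$ still lie in the boundary, so we can repeat the construction for each of them. The final Kleinian manifold is a product extension $H'$ of $H_1$. By (K2), it embeds in a finite cover $W$ whose fundamental group retracts onto $\pi_1(H')$.

The manifold $H'$ is taut and aspherical. Hence there is a map $W\to H'$ whose restriction to $H'$ is homotopic to the identity. It takes any surface homologous to $F_\pm$ in $W$ to a singular surface homologous to $F_\pm$ in $H'$. So $F_\pm$ is norm-minimizing in $W$.
\end{proof}

Let $N$ be the closure of $W-H'$. It is irreducible, because $H'$ does not lie in a ball. Its boundary consists of the surfaces $F_\pm$. These have no components of genus less than two, and both are norm-minimizing in $N$. We call a manifold with these properties \emph{taut}. Its finite covers are again taut.

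\section{Sutured torsion and Floer homology}\label{sec:floer}

Suppose that $(H,\gamma)$ is a balanced sutured manifold, possibly disconnected, and that $\rho\colon H_1(H)\to S^1$ is a character. Up to simple homotopy, $H$ is built from $R_-$ by attaching equal numbers of $1$--cells and $2$--cells. Let $\tau(H,\rho)$ be the absolute value of the determinant of the resulting boundary matrix, twisted by $\rho$. When it is nonzero, it is the modulus of the Reidemeister torsion of $(H,R_-)$. By duality, using $R_+$ gives the same number. This section is devoted to the following inequality.

\begin{prop}\label{prop:floer}
Let $X$ be a closed connected oriented $3$--manifold which contains a product extension $H'$ of $H$. Assume that the closure $N$ of $X-H'$ is taut. Then for every character $\rho$,
\[
\sum_{\s\ \text{non-torsion}}\dim\HFa(X,\s)\ \ge\ \tau(H,\rho).
\]
\end{prop}

We pass through monopole Floer homology. Let $F$ be a closed oriented surface in a closed $3$--manifold $Q$, with components of genus at least two. Let $\HM(Q|F)$ be the monopole Floer homology over $\Q$, summed over those $\s$ with $\langle c_1(\s),F_i\rangle=2g(F_i)-2$ for every component $F_i$. For disconnected $Q$ we take the tensor product over the components. The following facts are used.

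\begin{enumerate}
\item[(F1)] Cut $Q$ along two components of $F$ of equal genus and reglue them crosswise. This preserves $\HM(Q|F)$, provided that the two surfaces represent linearly independent homology classes \cite[Theorem~3.1]{KMsut}.

\item[(F2)] The same holds for two homologically independent tori crossing $F$, if the gluing matches up the curves in which they meet $F$. Here one uses the local coefficients $\Gamma_\eta$ defined by a $1$--cycle $\eta$ which meets each torus once \cite[Theorem~3.2 and Corollary~3.4]{KMsut}. We take these coefficients in the field of fractions of $\Q[\R]$.

\item[(F3)] If $Q$ is irreducible and $F$ is norm-minimizing, then $\HM(Q|F)\neq0$ \cite[Section~41.4]{KMbook}.

\item[(F4)] If $Q$ is connected and $b_1(Q)\ge2$, the Euler characteristics in the non-torsion $\Spinc$ structures are, up to sign, coefficients of the Turaev torsion of $Q$ \cite{KMbook,Tur}.

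\item[(F5)] The group $\HM(Q|F)$ is isomorphic to the corresponding summand of $\HFp$ \cite{KLT}, on which $U$ acts by zero \cite{Wu}. Hence $\dim\HM(Q|F)\le\sum_{\s}\dim\HFa(Q,\s)$, where the sum is over the same $\Spinc$ structures, up to conjugation.
\end{enumerate}
The isomorphisms in (F1) and (F2) are induced by cobordisms. They therefore respect the evaluation of $c_1$ on surfaces which are homologous through the cobordism, and in particular on $F$.

\begin{proof}[Proof of Proposition~\ref{prop:floer}]
Assume that $\tau(H,\rho)\neq0$, and put $F=F_+\cup F_-$.

\smallskip\noindent\textbf{Step 1: Doubling.}
Take $X$ together with $-X$, and give the two copies of $F$ the same orientation. For each component of $F$, cut along its two copies and reglue crosswise. The result is the disjoint union of the doubles $DH'$ and $DN$.

Each regluing is allowed by (F1). Indeed, in every component of $H'$ or $N$, the incoming and outgoing boundaries have the same Euler characteristic. So at no stage can a single component of $F$ separate, and two components cannot bound a region with the same co-orientation on both. Two components are thus either independent or homologous. In the homologous case the regluing disconnects the manifold, and (F1) applies to the inverse operation.

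By duality, $\HM(-X|F)$ and $\HM(X|F)$ have the same dimension. Also $\HM(DN|F)\ne0$ by (F3). Hence
\begin{equation}\label{eq:double}
\bigl(\dim\HM(X|F)\bigr)^2=\dim\HM(DH'|F)\cdot\dim\HM(DN|F)\ \ge\ \dim\HM(DH'|F).
\end{equation}

\smallskip\noindent\textbf{Step 2: Connecting the product part.}
The manifold $DH'$ contains $E\times S^1$. In each component of $E$, choose a non-separating curve $c_i$ and a curve $d_i$ meeting it once. Let $\eta$ be the sum of the $d_i$. Passing to the coefficients $\Gamma_\eta$ can only lower the dimension of the homology.

Apply (F2) repeatedly to the tori $c_i\times S^1$, each time joining two different components of $E$. We arrive at the double $Q$ of a product extension $H^*=H\cup(E^*\times[-1,1])$ in which $E^*$ is connected. Its boundary surfaces $F^*_\pm$ are connected and have the same genus $g$. So $\dim\HM(DH'|F)$ is at least the sum of the absolute values of those coefficients of the Turaev torsion of $Q$ for which $\langle c_1(\s),F_+^*\rangle=2g-2$. Here we used (F4), and $b_1(Q)\ge2$ holds because $E^*$ has positive genus.

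\smallskip\noindent\textbf{Step 3: The extreme coefficient.}
The sutures are null-homologous in $H$, and $E^*$ is connected. So $\rho$ extends over $H^*$, and we may take the extension to be nontrivial on $E^*$. Extend it over $Q$ by reflection.

Cutting $Q$ along $F_+^*$ gives two copies of $H^*$ glued along $F_-^*$. With $\rho$--twisted coefficients this is a homology product, with relative torsion of modulus $\tau(H,\rho)^2$. The twisted homology of $F_+^*$ is concentrated in degree one and has dimension $2g-2$.

Let $\phi$ be the class dual to $F^*_+$. By multiplicativity of torsion, the Turaev torsion of $Q$, evaluated at $\rho\cdot s^\phi$, equals $\tau(H,\rho)^2\det(1-sL)$ up to a factor $s^j$ and a complex number of modulus one. Here $L$ is an invertible matrix of size $2g-2$.

This polynomial in $s$ has the largest width allowed by the adjunction inequality. Its two extreme coefficients therefore come from the $\Spinc$ structures with $\langle c_1(\s),F_+^*\rangle=\pm(2g-2)$. One of them has modulus $\tau(H,\rho)^2$. Since $\rho$ is unitary and the Turaev torsion is symmetric under conjugation, the sum in Step~2 is at least $\tau(H,\rho)^2$. Now \eqref{eq:double} and (F5) complete the proof.
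\end{proof}

\section{Nearly fibered surfaces}\label{sec:transfer}

Let $\Delta$ denote the Fuglede--Kadison determinant of a square matrix over the group von Neumann algebra $\NN(\Gamma)$, set to zero if the matrix is not injective. We also use it on the larger algebra $\NN(\Gamma)^\Delta$ of affiliated operators $L$ with $\tr\log^+|L|<\infty$. There it is multiplicative, and each operator has a Brown measure \cite{HS}.

\subsection{A class on the boundary of a fibered cone}

For $\phi\in H^1(Y;\R)$, let $\tau^{(2)}(Y,\phi)(t)$ be the $L^2$--Alexander torsion \cite{DFL}. It is a positive function of $t>0$, defined up to a factor $t^c$. Hence
\[
D(\phi)=\log\tau^{(2)}(Y,\phi)(e)+\log\tau^{(2)}(Y,\phi)(e^{-1})
\]
is well defined. We recall the following from \cite{LS,DFL,LiuDeg}.
\begin{itemize}
\item $\tau^{(2)}(Y,\phi)(1)=e^{\vol(Y)/6\pi}$.
\item Under a finite cover, $D$ is multiplied by the degree.
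\item $D(u\phi)/u\to x(\phi)$ as $u\to\infty$.
\item If $\theta$ is a fibered class, then $D(u\theta)=u\,x(\theta)$ for all sufficiently large $u$.
\end{itemize}

\begin{lem}\label{lem:lip}
For all classes $\phi$ and $\alpha$ we have $D(\phi+\alpha)\le D(\phi)+x(\alpha)$.
\end{lem}

\begin{proof}
Choose a Heegaard splitting in which one handle on each side has a null-homologous, homotopically nontrivial core. Delete the corresponding row and column from the middle boundary matrix. This leaves a square matrix $B$ over $\Z\Gamma$.

The two remaining factors in the formula for the torsion \cite[Section~3]{DFL} have determinant $1$ for every $\phi$. So $\tau^{(2)}(Y,\phi)(t)$ is the determinant of $B$ twisted by $t^\phi$. By \cite[Theorem~4.1]{LiuDeg}, which holds for matrices over $\C\Gamma$, the logarithm of this determinant is convex along every affine line in $H^1(Y;\R)$. Thus $D$ is convex. Its asymptotic slope in the direction $\alpha$ is $x(\alpha)$, and the lemma follows.
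\end{proof}

\begin{prop}\label{prop:near}
For every $\varepsilon>0$, each hyperbolic $3$--manifold has a finite cover $Y$ with a fibered class $\theta$, a primitive integral class $\psi$ on the boundary of the fibered cone of $\theta$, and a number $u>0$ such that
\[
D(u\psi)-u\,x(\psi)\le\varepsilon\vol(Y).
\]
\end{prop}

\begin{proof}
By \cite{Agol}, some finite cover fibers and has a fundamental group which surjects onto a free group of rank two. Let $\theta$ be a fibered class, and consider its pseudo-Anosov suspension flow. Every class in the open fibered cone is positive on every closed orbit, and the closed orbits span the rational first homology \cite{Fried}. In particular, some closed orbit $\delta$ has nontrivial image in the free group.

By M.~Hall's theorem, this image belongs to a basis of a finite index subgroup. We obtain a cover $Y_0$ and a $\pi_1$--surjective map to a rose with petals $a,b,\dots$, under which a lift of $\delta$ represents $a$. We keep the names $\theta$ and $\delta$ for the lifts. Fix $u_0$ with $D(u_0\theta)=u_0x(\theta)$. This equality persists in all finite covers.

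Let $Y$ be the $m$--fold cyclic cover of $Y_0$ dual to the petal $b$. The preimage in $Y_0$ of a generic point of $a$ is a closed surface, and it lifts to $m$ disjoint copies in $Y$. The orbit $\delta$ also lifts, and a given lift has intersection number one with one of these copies. Let $\alpha$ be the class dual to that copy. Then $x(\alpha)$ is bounded independently of $m$.

The class $\theta-\theta(\delta)\alpha$ vanishes on a closed orbit, so it is outside the open fibered cone. The cone is rational. Hence $\psi_0=\theta-\lambda\alpha$ lies on its boundary for some rational $\lambda\in(0,\theta(\delta)]$. By Lemma~\ref{lem:lip},
\[
D(u_0\psi_0)-u_0x(\psi_0)\le 2u_0\lambda\,x(\alpha).
\]
The right side is bounded, while $\vol(Y)$ and $x(\theta)$ grow linearly in $m$. For large $m$ we have $\psi_0\ne0$, and we take $\psi$ to be its primitive positive multiple.
\end{proof}

\subsection{The transfer operator}

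For the rest of this section and the next, fix $Y,\theta,\psi,u$ as in Proposition~\ref{prop:near}, and let $\Gamma=\pi_1(Y)$. Choose a norm-minimizing surface $S$ dual to $\psi$, with no null-homologous union of components. Put
\[
r=x(\psi)=-\chi(S).
\]

The components $S_j$ of $S$ are quasi-Fuchsian. Otherwise one of them would be a fiber, by (K1) and because it is embedded and non-separating. The others would then be parallel to it. This would make $\psi$ a fibered class, which is impossible on the boundary of a fibered cone. It follows that $\theta$ is nonzero on each $S_j$, since otherwise $\pi_1(S_j)$ would have finite index in a fiber group.

Give $S_j$ a standard cell structure with one vertex, one face and $2g(S_j)$ edges. Choose it so that the first pair of dual edges $a_j,b_j$ has $\theta(a_j)\neq0$. Let $\mathbf a$ be the union of the loops $a_j$. Let $\EE$ be the set of the $r$ edges other than the $a_j$ and $b_j$.

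Suppose that we use coefficients in which $1-g$ is invertible whenever $g$ is conjugate to some $a_j^{\pm1}$. Then $\mathbf a$ is acyclic. Moreover, the coefficient of $b_j$ in the boundary of the $j$th face is $1-g$ for such a $g$, up to a unit. So the homology of $S$ is concentrated in degree one, and
\[
H_1(S)=H_1(S,\mathbf a)\quad\text{is free with basis }\EE .
\]

Let $M$ be $Y$ cut along $S$, with boundary $S_-\cup S_+$. Each component of $M$ meets both $S_-$ and $S_+$, in surfaces of equal Euler characteristic, because $S$ is norm-minimizing. So $M$ is built from $S_-$ by equal numbers of $1$--handles and $2$--handles. Let $A$ be the corresponding square boundary matrix over $\Z\Gamma$, and let $A'$ be the analogous matrix for $S_+$. We choose all lifts of cells over a single copy of $M$ in the infinite cyclic cover dual to $\psi$.

\begin{defn}
Suppose that $A$ is also invertible over the coefficients. The \emph{transfer operator} is the $r\times r$ matrix
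\[
T\colon H_1(S)=H_1(S_+)\longrightarrow H_1(M)\cong H_1(S_-)=H_1(S).
\]
\end{defn}

By construction, $T$ is a fixed product of matrices over $\Z\Gamma$ and of inverses of square matrices built from $A$ and the elements $1-g$. If $A'$ is invertible too, then so is $T$.

For a connected cover $X\to Y$ of degree $N$, we use the permutation representation of $\Gamma$, twisted by $t^\theta$. We denote the resulting matrices by $A_X(t)$, $A'_X(t)$ and $T_X(t)$.

\begin{lem}\label{lem:product}
The Laurent polynomials $\det A_X(t)$ and $\det A'_X(t)$ are nonzero.
\end{lem}

\begin{proof}
The classes $\psi$ and $\theta$ are independent, so the torsion of $X$ twisted by $s^\psi t^\theta$ is a Laurent polynomial $\tau(s,t)$ \cite{Tur}. For positive integers $p,q$, the class $p\psi+q\theta$ is fibered. Hence $\tau(z^p,z^q)$ has width $N(p\,x(\psi)+q\,x(\theta))$. For generic $(p,q)$ this is the width of the Newton polygon of $\tau$ in that direction. Letting $q/p\to0$ shows that $\tau$ has width $Nr$ in the variable $s$.

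Now work over the field $\Q(t)$. Let $P$ be the preimage of $S$, and let $Z$ be $X$ cut along $P$. The homology of $P$ is concentrated in degree one, where it has dimension $Nr$. The manifold $X$ is acyclic over $\Q(s,t)$. So the Mayer--Vietoris sequence shows that the homology of $Z$ is also concentrated in degree one, with the same dimension.

It also shows that $\tau$ equals $\det(i_--s\,i_+)$ up to a unit of $\Q(t)[s^{\pm1}]$, where $i_\pm\colon H_1(P)\to H_1(Z)$ are induced by the two inclusions. This determinant has width $Nr$ only if both $i_-$ and $i_+$ are invertible. Hence $Z$ is acyclic relative to either side of its boundary.
\end{proof}

\subsection{Growth of the transfer operator}

Let $X_n\to Y$ be a cofinal sequence of regular covers, of degrees $N_n$. A nontrivial element of $\Gamma$ acts without fixed points on the fiber of $X_n$ once $n$ is large. Therefore the trace of a fixed matrix over $\C\Gamma$, taken in the twisted representation and divided by $N_n$, equals its von Neumann trace for large $n$. This holds for all $t\in S^1$ at once.

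\begin{prop}\label{prop:L2}
The matrices $A$ and $A'$ are invertible over $\NN(\Gamma)^\Delta$. The transfer operator over this algebra satisfies
\[
\log\Delta(1-T^k)\ \ge\ k\Bigl(\frac1{6\pi}-\varepsilon\Bigr)\vol(Y)\qquad\text{for all }k\ge1 .
\]
\end{prop}

\begin{proof}
A nonzero integral Laurent polynomial has Mahler measure at least one. So for every $\delta>0$, Lemma~\ref{lem:product} gives
\[
0\le\frac1{N_n}\int_{S^1}\log|\det A_{X_n}(t)|^2\,dt\le\frac1{N_n}\int_{S^1}\log\det\bigl(A_{X_n}(t)^*A_{X_n}(t)+\delta\bigr)\,dt ,
\]
where $dt$ is the Haar probability measure. The last expression converges to $\tr\log(A^*A+\delta)$. Letting $\delta\to0$, we see that $A$ is injective and $\Delta(A)\ge1$. Likewise $\Delta(A')\ge1$. Also $\Delta(1-g)=1$ for every $g\ne1$. So all these matrices are invertible over $\NN(\Gamma)^\Delta$, and $T^{\pm1}$ are defined.

For $|z|=1$, the automorphism $g\mapsto z^{\psi(g)}g$ of $\NN(\Gamma)$ preserves the trace and multiplies $T$ by $z^{\pm1}$. Hence $\Delta(1-zT)$ depends only on $|z|$. Factoring $1-T^k$ over the $k$th roots of unity gives
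\[
\Delta(1-T^k)=\Delta(1-T)^k .
\]
If $\mu$ is the Brown measure of $T$, then averaging over the argument of $z$ gives
\[
\log\Delta(1-zT)=\int\log^+|z\lambda|\,d\mu(\lambda)\ge0 .
\]
The same holds for $T^{-1}$.

The chain complex of $Y$ is the mapping cone of the difference of the two inclusions of $S$ in $M$. We eliminate the invertible blocks, using either $S_-$ or $S_+$. The factors $1-g$ contribute nothing to the determinant. So a representative of $\log\tau^{(2)}(Y,\pm\psi)(e^v)$ is
\[
f(v)=\log\Delta(A)+\log\Delta(1-e^vT)=rv+\log\Delta(A')+\log\Delta(1-e^{-v}T^{-1}).
\]
Use the second expression at $v=u$ and the first at $v=-u$. This gives
\[
D(u\psi)=f(u)+f(-u)\ge ru+\log\Delta(A).
\]
By Proposition~\ref{prop:near}, $\log\Delta(A)\le\varepsilon\vol(Y)$. Since $f(0)=\vol(Y)/6\pi$, we conclude that $\log\Delta(1-T)\ge(1/6\pi-\varepsilon)\vol(Y)$.
\end{proof}

\begin{prop}\label{prop:sing}
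Fix $k\ge1$. Let $t_n\in S^1$ be any points, other than roots of unity, at which $A_{X_n}$ is invertible. Put $L_n=T_{X_n}(t_n)^k$. Then
\[
\liminf_{n\to\infty}\frac{\log\det(1+L_nL_n^*)}{2N_n}\ \ge\ k\Bigl(\frac1{6\pi}-\varepsilon\Bigr)\vol(Y)-\frac r2 .
\]
\end{prop}

\begin{proof}
We claim that the counting measure of the singular values of $L_n$, divided by $N_n$, converges weakly to the spectral measure of $|T^k|$.

In the product defining $T^k$, replace each inverse $B^{-1}$ by $h_\delta(B^*B)B^*$, where $h_\delta(s)=1/\max(s,\delta)$. The modified product is bounded, and it is a uniform limit of polynomial expressions. So its singular value distributions converge.

Each $B$ is injective over $\NN(\Gamma)$. Hence the modification changes $T^k$ by an operator of von Neumann rank at most $\eta(\delta)$, and changes $L_n$ by a matrix of rank at most $(\eta(\delta)+o(1))N_n$, where $\eta(\delta)\to0$ as $\delta\to0$. A perturbation of rank $m$ changes the counting function of the singular values by at most $m$. This proves the claim.

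The function $\frac12\log(1+s^2)$ is continuous and nonnegative. So the lower limit in the statement is at least $\frac12\tr\log(1+|T^k|^2)$. Since $1+s\le\sqrt{2(1+s^2)}$, we have
\[
\tfrac12\tr\log(1+|T^k|^2)\ \ge\ \tr\log(1+|T^k|)-\tfrac r2\log2\ \ge\ \log\Delta(1-T^k)-\tfrac r2 .
\]
Now apply Proposition~\ref{prop:L2}.
\end{proof}

\section{The crossbar}\label{sec:cross}

For $k\ge1$, let $M_k$ be a stack of $k$ copies of $M$, each glued to the next along $S$. Let $M_0=S\times[-1,1]$. The boundary of $M_k$ consists of a bottom copy $S_-$ and a top copy $S_+$ of $S$, and there is a natural map $M_k\to Y$. The transfer operator from the top to the bottom is $T^k$.

We draw a graph on each end. On $S_+$, take $\mathbf a$, together with $r$ parallel copies $e^f$ ($f\in\EE$) of each edge $e\in\EE$. On $S_-$, take $\mathbf a$, together with the edges $f\in\EE$, each subdivided into $r$ consecutive edges $f^e$ ($e\in\EE$). The edges $b_j$ are not used.

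\begin{defn}
The \emph{crossbar} $H(k)$ is the oriented manifold obtained from $M_k$ by attaching, for each pair $(e,f)\in\EE\times\EE$, a $1$--handle joining the midpoints of $e^f$ and $f^e$.

To define the sutures, start with thin ribbon neighborhoods of the two graphs. The foot of each handle cuts one ribbon edge into two halves. Join the two halves of $e^f$ to the two halves of $f^e$ by two disjoint strips running along the handle. The resulting surface is $R_-$, and its complement in the boundary is $R_+$.
\end{defn}

Let $\mathcal L\subset M_k$ consist of the two copies of $\mathbf a$ and the $r(r-1)$ subdivision points. Up to simple homotopy, $R_-$ is $\mathcal L$ with $2r^2$ arcs attached. Likewise $H(k)$ is $M_k$ with the same arcs attached, and with one $2$--cell for each handle. The boundary of this $2$--cell consists of $e^f$, $f^e$ and two of the arcs. In particular,
\[
\chi(H(k),R_-)=-r-r(r-1)+r^2=0 .
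\]
The manifold $H(k)$ is connected, and $R_\pm$ have no closed components. So it is a balanced sutured manifold.

The next proposition is the purpose of the construction.

\begin{prop}\label{prop:cross}
Let $X\to Y$ be a connected regular cover of degree $N$, and let $k\ge0$. There is a point $t\in S^1$, not a root of unity, at which $A_X$ is invertible and for which the following holds, with $L=T_X(t)^k$.

Suppose that $\widetilde H\to H(k)$ is a cover of degree $d$, and that its restriction $B\to M_k$ is a union of components of the pullback of $X$. Then $\widetilde H$ has a character $\rho$ with
\[
\frac1d\log\tau(\widetilde H,\rho)\ \ge\ \frac{\log\det(1+LL^*)}{2N}-\frac r2 .
\]
\end{prop}

\begin{proof}
We use characters which equal $t^\theta$ on $B$. The holonomies along the lifted handles can then be chosen arbitrarily and independently.

\smallskip\noindent\textbf{Step 1: A formula for the torsion.}
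Let $L_B$ be the transfer operator of $B$. It is a square matrix of size $rd$. Its columns are indexed by the lifts $\alpha$ of the edges in $\EE$ to the top of $B$, and its rows by the lifts $\beta$ to the bottom. Call the element of $\EE$ under $\alpha$ or $\beta$ its \emph{type}.

Write $\alpha\sim\beta$ if a handle joins a parallel copy of $\alpha$ to a piece of $\beta$. For each pair of types, this relation is a bijection between the top edges of the first type and the bottom edges of the second.

The twisted homology of $B$ relative to the preimage of $\mathcal L$ is concentrated in degree one. It has as a basis the lifts of the edges $f^e$. With this basis, the torsion is a rational function $\omega_B(t)$. It is the product of the determinants of $A$ on the $k$ layers of $B$, and of factors $\det(1-g)^{\pm1}$ coming from the loops $a_j$ on the top and the faces on the bottom.

Each lifted handle adds one relation. It says that a lift of $f^e$ equals $z_{\alpha\beta}$ times a lift of $e^f$, where $z_{\alpha\beta}\in S^1$ is determined by the holonomy along the handle and can take any value. A parallel copy of $\alpha$ represents the class $L_B\alpha$, and $\beta$ is the sum of its $r$ pieces. Using $\det(1-PQ)=\det(1-QP)$, we obtain
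\begin{equation}\label{eq:torsion}
\tau(\widetilde H,\rho)=|\omega_B(t)|\cdot|\det(1-L_BZ)| .
\end{equation}
Here $Z$ has the entry $z_{\alpha\beta}$ when $\alpha\sim\beta$, and zero otherwise.

\smallskip\noindent\textbf{Step 2: The choice of $t$.}
Let $\omega_X$ be the function $\omega_B$ for the full pullback of $X$. The factors $\det(1-g)$ have Mahler measure one. So Lemma~\ref{lem:product} gives $\int_{S^1}\log|\omega_X|\ge0$. We can therefore choose $t$, not a root of unity, with $A_X(t)$ invertible and $|\omega_X(t)|\ge1$.

Since $X$ is regular, all components of the pullback over a given component of $M_k$ are isomorphic regular covers. As $B$ has constant degree $d$, it follows that
\begin{equation}\label{eq:power}
|\omega_B(t)|=|\omega_X(t)|^{d/N}\ge1,\qquad \det(1+L_BL_B^*)=\det(1+LL^*)^{d/N}.
\end{equation}
It also follows that the automorphism group of the cover $B\to M_k$ is transitive on the top edges of each type, and on the bottom edges of each type. This group commutes with $L_B$.

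\smallskip\noindent\textbf{Step 3: Random holonomies.}
Put $m=rd$. Choose the $z_{\alpha\beta}$, and the entries of a diagonal matrix $\Theta$, independently and uniformly in $S^1$. Then $|\det(\Theta-L_BZ)|$ has the same distribution as $|\det(1-L_BZ)|$.

The columns of $\Theta-L_BZ$ are independent. The column indexed by $\beta$ has second moment matrix
\[
C_\beta=\beta\beta^*+\sum_{\alpha\sim\beta}(L_B\alpha)(L_B\alpha)^*,
\]
where we regard $\alpha$ and $\beta$ as standard basis vectors. By multilinearity, the expectation of $|\det(\Theta-L_BZ)|^2$ is the coefficient of $\prod_\beta w_\beta$ in
\[
P(w)=\det\Bigl(\sum_\beta w_\beta C_\beta\Bigr).
\]
For positive semidefinite matrices $C_\beta$, Gurvits proved that this coefficient is at least
\[
\frac{m!}{m^m}\,\inf_{w>0}\frac{P(w)}{\prod_\beta w_\beta};
\]
see \cite{Gur}. Note that $m!/m^m\ge e^{-m}$.

\smallskip\noindent\textbf{Step 4: The infimum.}
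For real vectors $p=(p_\beta)$ and $q=(q_\alpha)$, put
\[
\Phi(p,q)=\log\det\bigl(\diag(e^{p})+L_B\diag(e^{q})L_B^*\bigr).
\]
By the Cauchy--Binet formula, the determinant is a polynomial in the $e^{p_\beta}$ and $e^{q_\alpha}$ with nonnegative coefficients. So $\Phi$ is convex and increasing. It is also invariant under the automorphisms of $B$. Hence $\Phi(p,q)\ge\Phi(\bar p,\bar q)$, where the bar replaces each entry by the average over all edges of the same type.

Given $w>0$, take $p_\beta=\log w_\beta$ and $q_\alpha=\log\sum_{\beta\sim\alpha}w_\beta$. Then $\log P(w)=\Phi(p,q)$. We have $q_\alpha\ge p_\beta$ whenever $\alpha\sim\beta$, and $\sim$ is a bijection between any two types. So every entry of $\bar q$ is at least $\mu=\max_\beta\bar p_\beta$. Therefore
\[
\log P(w)\ \ge\ \log\det\bigl(\diag(e^{\bar p})+e^\mu L_BL_B^*\bigr)\ \ge\ \sum_\beta p_\beta+\log\det(1+L_BL_B^*),
\]
where the second inequality uses $\diag(e^{\bar p})\le e^\mu$.

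Together with Step~3, this shows that some choice of holonomies has
\[
|\det(1-L_BZ)|^2\ge e^{-rd}\det(1+L_BL_B^*).
\]
The proposition follows from \eqref{eq:torsion} and \eqref{eq:power}.
\end{proof}

\begin{lem}\label{lem:taut}
The sutured manifold $H(0)$ is taut.
\end{lem}

\begin{proof}
It is irreducible. By Proposition~\ref{prop:cross} with $X=Y$, its torsion is nonzero at some character. The torsion is the Euler characteristic of sutured Floer homology \cite{FJR}, which vanishes for irreducible sutured manifolds that are not taut \cite[Proposition~9.18]{Juh}.
\end{proof}

\section{Floer homology of deep covers}\label{sec:proof}

\begin{proof}[Proof of the lower bound in Theorem~\ref{thm:main}]
Fix $\varepsilon>0$. For large $n$, the manifold $X_n$ is a regular cover of the manifold given by Proposition~\ref{prop:near}, and the sequence is still cofinal. So we may assume that $Y$ is that manifold, and we use the notation of Sections~\ref{sec:transfer} and~\ref{sec:cross}.

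\smallskip\noindent\textbf{Step 1: Placing the crossbar.}
The components of $S$ are quasi-Fuchsian. By Lemma~\ref{lem:handles}, $H(0)$ is the Kleinian manifold of a convex cocompact group $K\subset\Gamma$. By Lemma~\ref{lem:taut}, Theorem~\ref{thm:real} applies. We obtain a normal subgroup $\Gamma_0$, a cover $H_1\to H(0)$ of degree $d_1=[K:K\cap\Gamma_0]$, and a product extension $H'$ of $H_1$ inside a cover $W\to Y$. The closure $N$ of $W-H'$ is taut. Put
\[
c=\deg(W\to Y)/d_1 .
\]
All of these are now fixed.

Let $S_1\subset H_1$ be the preimage of $S\times\{0\}$. Each component of $S_1$ is homotopic in $W$ to a component of the preimage of $S$. Different components of $S_1$ are not homotopic in $H'$, and hence not in $W$, because of the retraction. By Waldhausen's isotopy theorem \cite{Wald}, we may assume that $S_1$ is a union of components of the preimage of $S$.

\smallskip\noindent\textbf{Step 2: Inserting the stack.}
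Let $X_0=\Hy/\Gamma_0$, let $d_0$ be its degree over $Y$, and let $P_0\subset X_0$ be the preimage of $S$. Since $\Gamma_0$ is normal, the components of $P_0$ and of $S_1$ over $S_j$ are all isomorphic to the cover defined by $\pi_1(S_j)\cap\Gamma_0$. So $P_0$ is isomorphic, as a cover of $S$, to $d_0/d_1$ copies of $S_1$.

Take $d_0/d_1$ copies of $W$ and cut them along the copies of $S_1$. For an integer $k\ge1$, insert a stack of $k$ copies of $X_0$ cut along $P_0$. The result is a finite cover of $Y$. Let $Y_k$ be one of its components.

If $Y_k$ contains $j$ copies of $W$, then it has degree $jd_1(k+c)$ over $Y$. It contains a product extension of a cover of $H(k)$ of degree $jd_1$. The complement of this product extension consists of $j$ copies of $N$.

\smallskip\noindent\textbf{Step 3: Passing to $X_n$.}
By cofinality, $X_n$ covers $Y_k$ for all large $n$. Let $N_n$ be its degree over $Y$. Then $X_n$ contains a product extension of a cover $\widetilde H_n\to H(k)$ of degree
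\[
d_n=N_n/(k+c).
\]
The complement is a finite cover of copies of $N$, so it is taut.

The part of $\widetilde H_n$ over $M_k$ lies in $X_n$, compatibly with the map $M_k\to Y$. It is therefore a union of components of the pullback of $X_n$. Propositions~\ref{prop:floer}, \ref{prop:cross} and~\ref{prop:sing} now give
\[
\liminf_{n\to\infty}\frac1{d_n}\log\sum_{\s\ \text{non-torsion}}\dim\HFa(X_n,\s)\ \ge\ k\Bigl(\frac1{6\pi}-\varepsilon\Bigr)\vol(Y)-r .
\]
Since $\vol(X_n)=(k+c)\,d_n\vol(Y)$, the lower limit in the theorem is at least
\[
\frac{k}{k+c}\Bigl(\frac1{6\pi}-\varepsilon\Bigr)-\frac{r}{(k+c)\vol(Y)} .
\]
Neither $c$ nor $r$ depends on $k$. Let $k\to\infty$, and then let $\varepsilon\to0$.
\end{proof}

\section{Appendix: The upper bound}

The injectivity radius tends to infinity along a cofinal sequence of regular covers. So the following proposition completes the proof of Theorem~\ref{thm:main}. Upper bounds of this kind, obtained by counting generators, also appear in \cite{LiuEnt}. To control admissibility we put a basepoint on both sides of each $\alpha$--curve, a property which nice diagrams have automatically; see \cite[Section~3]{OSS}.

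\begin{prop}
There is a constant $C$ such that $\dim\HFa(X)\le e^{C\vol(X)}$ for every hyperbolic $3$--manifold $X$ with injectivity radius at least one.
\end{prop}

\begin{proof}
Such a manifold has a triangulation with universally bounded vertex degrees and with $O(\vol(X))$ simplices; see \cite{KR}. Let $\Sigma$ be the boundary of a neighborhood of the $1$--skeleton. Take an $\alpha$--curve for each edge and a $\beta$--curve for each triangle. The components of $\Sigma-\alphas$ correspond to the vertices, and those of $\Sigma-\betas$ to the tetrahedra.

For each vertex, put a basepoint in the corresponding component of $\Sigma-\alphas$, and surround it by a small new $\beta$--circle. For each tetrahedron, put a basepoint in the corresponding component of $\Sigma-\betas$, and surround it by a small new $\alpha$--circle. Now every component of $\Sigma-\alphas$ and of $\Sigma-\betas$ contains exactly one basepoint. We have a multi-pointed Heegaard diagram for $X$.

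In each component of $\Sigma-\alphas$, push disjoint fingers from all the boundary circles toward the basepoint, until the elementary domain of the basepoint touches each of them. Each component has bounded complexity. So the resulting diagram has $O(\vol(X))$ intersection points.

Every $\alpha_i$ now has a domain with a basepoint on each of its two sides. Suppose that $\alpha_i$ appears with coefficient $m$ in the boundary of a periodic domain. Looking across $\alpha_i$ from these two basepoints, we find the local multiplicities $m$ and $-m$. So a nonnegative periodic domain has no $\alpha$--curves in its boundary. It is then constant on the components of $\Sigma-\betas$, and hence zero. Thus the diagram is admissible.

The homology of this diagram is a direct sum of copies of $\HFa(X)$ \cite{OSlinks}. Each generator is a set of intersection points, so there are at most $2^{O(\vol(X))}$ generators.
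\end{proof}

\end{document}
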